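\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\times}
\newcommand{\wo}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\dd}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Symp}{\operatorname{Symp}}
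\newcommand{\Diff}{\operatorname{Diff}}

\title{Overtwisted Symplectic Four-Manifolds\\ and a Universal Symplectic $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit a subset, called a funnel, whose presence makes a symplectic
four-manifold flexible. We prove an extension theorem for deformations of
symplectic forms on such manifolds. Its consequences include:
\begin{itemize}
\item A parametric $h$-principle with compact support for symplectic forms.
\item An $h$-principle for equidimensional symplectic embeddings of arbitrary
compact symplectic four-manifolds with boundary.
\item On every open four-manifold, existence and uniqueness up to isotopy, in
each formal class, of a symplectic form that is overtwisted at infinity.
\item An explicit symplectic $\R^4$ into which every symplectic $\R^4$ embeds.
\end{itemize}
\end{abstract}

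\tableofcontents

\section{Motivation and main results}\label{sec:main}

\subsection{Questions}

J.~Swoboda and F.~Ziltener \cite[Questions 1 and 5]{SZ} ask what a subset can
reveal about the surrounding symplectic manifold, and in particular how subsets
can tell symplectic structures apart. Their answers are rigidity results. For
instance, they show that a symplectic form on $\R^{2n}$ is stably exotic as
soon as it admits a closed regular coisotropic submanifold of infinite minimal
action. Here we study the converse problem.

\begin{question}\label{q:same}
Is there a subset whose presence forces two symplectic structures to be
isomorphic, unless algebraic topology distinguishes them?
\end{question}

In contact topology the overtwisted disk is such a subset \cite{El89,BEM}. For
symplectic forms, the relevant topological invariant is the \emph{formal class}.
It consists of the de Rham class of the form and its homotopy class among
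non-degenerate two-forms. On an open manifold, two symplectic forms in the same
formal class are joined by a path of symplectic forms \cite{Gr69}. Such a path
need not come from an isotopy. All positively oriented symplectic forms on
$\R^4$ have the same formal class, whatever their capacities are and whatever
subsets they contain. This leads to a second problem.

\begin{question}[Universality]\label{q:univ}
Is there one symplectic $\R^4$ that contains all the others?
\end{question}

We answer both questions affirmatively, the first one in dimension four. See
Theorem \ref{thm:class} and Corollary \ref{cor:U}.

\subsection{Funnels and extension of deformations}

Let $(\rho,\theta,z)$ be cylindrical coordinates on $\R^3$. We consider the
standard overtwisted contact form and its symplectization,
\[
\alpha:=\cos\rho\,dz+\rho\sin\rho\,d\theta,\qquad
\U:=\big(\R^3\x(0,\infty),\,d(r\alpha)\big).
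\]
For $\eps\in(0,1)$ and a compact interval $I$ of positive length we put
\begin{gather}
B:=\{\rho\le\pi+\eps,\ z\in I\},\qquad
N:=\{|\rho-\pi|\le\eps,\ z\in I\},\nonumber\\
\label{eq:F}
\F:=\big(B\x(0,\eps]\big)\cup\big(N\x(0,\infty)\big)\sub\U.
\end{gather}
The ball $B$ is a neighborhood of an overtwisted disk, and the solid torus $N$
is a neighborhood of the Legendrian boundary of this disk.

A \emph{funnel} in a symplectic four-manifold $M$ is the image of such a set
$\F$ under a symplectic embedding into the interior of $M$ that is defined near
$\F$ and whose restriction $\F\to M$ is proper. Both $\eps$ and $I$ may be
arbitrarily small. The symplectization of every overtwisted contact
three-manifold contains a funnel. So does the completion of every Weinstein
cobordism with overtwisted negative boundary, even if the positive boundary is
the standard sphere (see Section \ref{subsec:remarks}).

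By a \emph{family} we mean a smooth family parametrized by a compact convex
subset $D$ of a Euclidean space. For families, the expressions ``near'' and
``compactly supported'' refer to a neighborhood and a compact set that do not
depend on the parameter. All our results rest on the following theorem.

\begin{thm}[Extension of deformations]\label{thm:ext}
Let $W$ be a four-manifold with compact boundary and $(\om_k)_{k\in D}$ a family
of symplectic forms on $W$ that have a common funnel in each component of $W$.
Let $(\beta_{k,s})_{(k,s)\in D\x[0,1]}$ be a family of one-forms defined near
$\dd W$, such that $\beta_{k,0}=0$ and $\om_k+d\beta_{k,s}$ is symplectic. Then
there is a compactly supported family of one-forms $\wt\beta_{k,s}$ on $W$ such
that
\[
\wt\beta_{k,0}=0,\qquad \wt\beta_{k,s}=\beta_{k,s}\text{ near }\dd W,\qquad
\om_k+d\wt\beta_{k,s}\text{ is symplectic on }W.
\]
For those $k$ for which $\beta_{k,s}=0$ for all $s$, we also have
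$\wt\beta_{k,s}=0$ for all $s$.
\end{thm}

Here ``common'' means that one embedding of $\F$ is symplectic for all $\om_k$.
The deformation may be arbitrarily large, and no convexity of $\dd W$ is
assumed.

\subsection{Two $h$-principles}

From now on manifolds have empty boundary, unless we say otherwise.

\begin{thm}[Symplectic forms]\label{thm:h}
Let $(M,\om)$ be a connected symplectic four-manifold with a funnel $\F$, and
$D$ a closed ball of any dimension. Let $(\eta_k)_{k\in D}$ be a family of
non-degenerate two-forms and $(\beta_k)_{k\in D}$ a family of one-forms. Assume
that $\eta_k-\om$ and $\beta_k$ are compactly supported in $M\wo\F$, and that
$\eta_k=\om+d\beta_k$ for $k\in\dd D$.

Then there is a compactly supported family of one-forms $\beta_k'$ on $M$, equal
to $\beta_k$ for $k\in\dd D$, such that every $\om+d\beta'_k$ is symplectic. The
families $\om+d\beta_k'$ and $\eta_k$ are homotopic through non-degenerate
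forms, relative to $\dd D$ and to the complement of a compact set.
\end{thm}

For $D=[0,1]$ Moser's argument turns this into a uniqueness theorem: the
symplectic forms $\eta_0$ and $\eta_1$ are related by a compactly supported
isotopy of $M$.

\begin{cor}[Symplectic embeddings]\label{cor:emb}
Let $(M,\om)$ be a connected symplectic four-manifold, $(K,\si)$ a compact
symplectic four-manifold with non-empty boundary, and $f:K\to M$ a smooth
embedding. Assume that each component of $M\wo f(K)$ contains a funnel. Then $f$
is isotopic to a symplectic embedding if and only if $f^*\om$ and $\si$ have the
same formal class.
\end{cor}

In particular, a manifold with a single funnel contains a copy of every bounded
open subset of every symplectic $\R^4$.

\subsection{Classification and a universal symplectic $\R^4$}

Let $M$ be a connected non-compact four-manifold. We call a symplectic form on
$M$ \emph{overtwisted at infinity} iff for every compact set $K\sub M$, each
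component of $M\wo K$ with non-compact closure contains a funnel of $M$.

\begin{thm}[Classification]\label{thm:class}\leavevmode
\begin{enumerate}[(i)]
\item\label{class:ex} Every pair consisting of a class in $H^2(M;\R)$ and a
homotopy class of non-degenerate two-forms is the formal class of a symplectic
form that is overtwisted at infinity.
\item\label{class:un} If $\om$ and $\si$ are overtwisted at infinity and have
the same formal class, then $\si=g^*\om$ for a diffeomorphism $g$ isotopic to
the identity.
\item\label{class:max} If $\om$ is overtwisted at infinity and $\si$ is any
symplectic form with the same formal class, then $(M,\si)$ embeds symplectically
into $(M,\om)$.
\end{enumerate}
\end{thm}

The manifold $\U$ is diffeomorphic to $\R^4$. It is overtwisted at infinity,
since the interval $I$ in the definition of $\F$ can be moved arbitrarily far
away. We write $\Symp_c$ and $\Diff_c$ for the groups of compactly supported
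symplectomorphisms and diffeomorphisms.

\begin{cor}[Universal $\R^4$]\label{cor:U}\leavevmode
\begin{enumerate}[(i)]
\item\label{U:univ} For every symplectic form $\si$ on $\R^4$, the whole of
$(\R^4,\si)$ embeds symplectically into $\U$. If $\si$ is overtwisted at
infinity, then $(\R^4,\si)$ is symplectomorphic to $\U$.
\item\label{U:hom} Let $A\sub\U$ be a smoothly embedded closed four-ball. Every
symplectic embedding of a neighborhood of $A$ into $\U$ agrees near $A$ with a
compactly supported Hamiltonian diffeomorphism.
\item\label{U:symp} For every $i\ge1$ the map
$\pi_i\Symp_c(\U)\to\pi_i\Diff_c(\R^4)$ has finite kernel and cokernel.
\end{enumerate}
\end{cor}

\subsection{Remarks, examples, related work, organization of the article}
\label{subsec:remarks}

\subsubsection*{Remarks}

\noindent{\bf On the proof of Theorem \ref{thm:ext}.} An arbitrarily thin collar
of $\dd W$ must be made to hold a deformation of a given size. We create the
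necessary room by inflating the form along a symplectic surface that runs through
the collar. An immersed surface of this kind is easy to find, but it may have
negative double points, and these prevent inflation. We pull all double points
to the end $r=0$ of the funnel. There we cancel them against a cylinder over an
unknot with large self-linking number.

\medskip
\noindent{\bf On the hypotheses.} The two parts of a funnel have different
roles. The double points are removed in $B\x(0,\eps]$, and the inflation is cut
off in $N\x(0,\infty)$. The second part cannot be omitted, since Corollary
\ref{cor:emb} forces infinite volume. We make no claim about closed manifolds or
manifolds of finite volume.

\subsubsection*{Examples}

\noindent{\bf Weinstein cobordisms.} Let $X$ be a four-dimensional Weinstein
cobordism whose negative boundary $Y$ is overtwisted, and complete it at both
ends. The points of $Y$ whose Liouville trajectories do not reach the positive
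boundary form a closed set. This set is a finite union of submanifolds of
dimension at most one. After a small contact isotopy it misses the boundary of a
standard overtwisted disk, and hence a solid torus $N$ around this boundary. The
Liouville flow then provides a funnel. By \cite{EH} the positive boundary can be
any closed connected contact three-manifold. Hence Corollary \ref{cor:emb}
applies to certain manifolds that are obtained from the standard $\R^4$ by
replacing one small ball.

\medskip
\noindent{\bf Symplectizations.} Let $Y$ be a connected open contact
three-manifold that has overtwisted disks outside every compact set. Its
symplectization is overtwisted at infinity. If $Y$ is the Whitehead manifold,
then $Y\x\R$ is diffeomorphic to $\R^4$, so the symplectization is $\U$. Thus
non-homeomorphic contact three-manifolds can have symplectomorphic
symplectizations. According to N.~Iida \cite{Ii}, this does not happen for
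closed overtwisted three-manifolds.

\subsubsection*{Related work}

\noindent{\bf Exotic forms.} The existence of exotic symplectic forms on $\R^4$
follows from M.~Gromov's work \cite{Gr85}, and R.~Casals \cite{Ca} proved that
$\U$ is exotic. By Corollary \ref{cor:U}(\ref{U:univ}), the closed exact
Lagrangian surfaces that are used in \cite{SZ} to produce stably exotic forms
all occur in $\U$. Corollary \ref{cor:U}(\ref{U:symp}) should be compared with
the contractibility of $\Symp_c$ for the standard $\R^4$ \cite{Gr85}.

\medskip
\noindent{\bf Flexibility.} The closest earlier result is due to Y.~Eliashberg
and E.~Murphy \cite{EMcob}. They proved an \emph{existence} $h$-principle for
symplectic cobordisms with overtwisted negative boundary, assuming in dimension
four that the positive boundary is overtwisted as well. In dimension greater
than four, flexible Weinstein structures satisfy uniqueness and embedding
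$h$-principles \cite{CE,EMcap}, and overtwisted symplectizations contain closed
exact Lagrangians \cite{Mu}. The results above concern uniqueness and embeddings
in dimension four, and they involve no Weinstein or Liouville structure. Theorem
\ref{thm:class} and its terminology are modeled on Eliashberg's classification
of contact structures that are overtwisted at infinity \cite{El93}.

\medskip
\noindent{\bf Methods.} Inflation is due to F.~Lalonde and D.~McDuff \cite{LM}.
The idea of disposing of double points in a flexible negative end appears, for
Lagrangians of higher dimension, in \cite{EMcap}. Proposition \ref{prop:fill} is
a variant for links of a theorem of S.~Baader, K.~Cieliebak, and T.~Vogel
\cite{BCV}. The passage from Theorem \ref{thm:ext} to Theorem \ref{thm:h}
follows the pattern of Gromov's theory of flexible sheaves \cite{GrPDR}.

\subsubsection*{Organization of the article}

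Section \ref{sec:back} states the three classical $h$-principles that we use,
and constructs symplectic surfaces bounded by certain transverse links. The
results of Section \ref{sec:main} are proved in Section \ref{sec:proofs}.
Appendix \ref{sec:aux} records some standard facts.

\section{Background and a further result}\label{sec:back}

A \emph{domain} in a manifold is a closed subset, possibly empty, that is a
submanifold of codimension zero with smooth boundary. Symplectic surfaces carry
their symplectic orientation. Contact structures are cooriented, and transverse
links are oriented positively.

\begin{thm}[Gromov \cite{Gr69}, see {\cite[Sections 7.2 and 10.2]{EMi}}]
\label{thm:G}
Let $\om$ be a closed two-form on a manifold $X$, and $A\sub X$ a domain with
compact boundary such that no component of $X\wo A$ has compact closure. Let
$(\eta_k,\beta_k)_{k\in D}$ be a family of pairs, each consisting of a
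non-degenerate two-form and a one-form. Assume that the equation
\begin{equation}\label{eq:hol}
\eta_k=\om+d\beta_k
\end{equation}
holds near $A$ for all $k$, and on $X$ for $k\in\dd D$. Then the family is
homotopic to one that satisfies (\ref{eq:hol}) everywhere. The homotopy is
constant near $A$ and for $k\in\dd D$.
\end{thm}

This is the relative parametric $h$-principle for open invariant relations,
applied to the condition ``$u^*\om+d\beta$ is non-degenerate'' on a map
$u:X\to X$ and a one-form $\beta$. The homotopy from $\id$ to $u$ gives a
primitive of $u^*\om-\om$ that vanishes near $A$ and for $k\in\dd D$. We absorb
it into $\beta$.

\begin{thm}[Gromov {\cite[3.4.2]{GrPDR}}, see {\cite[Section 16.4]{EMi}}]
\label{thm:imm}
Let $S$ be a compact connected oriented surface with boundary, and $f$ a smooth
map from $S$ to a symplectic four-manifold $(\Om,\om)$. If $f^*\om>0$ near
$\dd S$ and $\int_Sf^*\om>0$, then $f$ is homotopic, relative to a neighborhood
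of $\dd S$, to an immersion $f'$ with $f'^*\om>0$.
\end{thm}

This is the relative $h$-principle for isosymplectic immersions. It is applied
to an area form that equals $f^*\om$ near $\dd S$ and has the same integral. The
required bundle monomorphism exists because the space of linear symplectic
embeddings $\R^2\to\R^4$ is homotopy equivalent to $S^3$.

\begin{thm}[Eliashberg \cite{El89}, see {\cite[Theorem 1.2]{BEM}}]\label{thm:E}
Let $Y$ be a three-manifold and $A\sub Y$ a closed set with connected non-empty
complement. A plane field that is contact near $A$ is homotopic, relative to a
neighborhood of $A$, to a contact structure that is overtwisted on $Y\wo A$. Any
two such contact structures are homotopic through contact structures, relative
to a neighborhood of $A$.
\end{thm}

Let $T$ be a transverse link in a contact three-ball $(Y,\xi)$, and $\Si$ a
Seifert surface for $T$. The \emph{self-linking number} $\slk(T)$ is minus the
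Euler number of $\xi|_\Si$, relative to the outward pointing section of
$\xi\cap T\Si$ along $T$. It is additive for split unions, and
$\slk(T)\equiv\chi(\Si)\bmod 2$. See \cite{Ge} for these and other basic facts
about transverse and Legendrian links.

A cylinder $T\x(a,b)$ in the symplectization $Y\x(0,\infty)$ is symplectic iff
$T$ is transverse. Contact embeddings lift to symplectic embeddings of
symplectizations, and these lifts commute with the dilations $r\mapsto cr$.

\begin{prop}[Symplectic filling of a link]\label{prop:fill}
Let $(Y,\xi)$ be an open contact three-ball and $T\sub Y$ a transverse link with
overtwisted complement. Assume that $T$ has a connected Seifert surface $\Si$
with $\slk(T)\ge-\chi(\Si)$. Then for every $r_0>0$ there is a compact connected
embedded symplectic surface in $Y\x(0,r_0]$ that has boundary $T\x\{r_0\}$ and
agrees with $T\x(0,r_0]$ near $Y\x\{r_0\}$.
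\end{prop}

\begin{proof}
By adding small handles to $\Si$ we arrange that $\slk(T)=-\chi(\Si)$. Near each
component of $T$ we choose coordinates $(\vartheta,x,y)\in S^1\x\R^2$ that induce
the framing of $\Si$, such that $T=\{x=y=0\}$ and $\xi=\ker(d\vartheta+x\,dy)$.
After an isotopy we have $\Si=\{y=0,\,x\ge0\}$ there. We extend $y$ to the normal
coordinate of a product neighborhood of $\Si$.

Since $\Si$ is connected, it carries a one-form $\lambda$ with $d\lambda>0$ that
equals $e^{-x}d\vartheta$ on a collar of $T$. We choose a function $u$ on $\Si$
that equals $xe^{-x}$ near $T$, is a non-decreasing function of $x$ on the
collar, and is a positive constant elsewhere. Then $\alpha_1:=\lambda+u\,dy$
satisfies
\[
\alpha_1\wedge d\alpha_1=(u\,d\lambda+\lambda\wedge du)\wedge dy>0,
\]
because on the collar the bracket equals $e^{-x}(u+u')\,d\vartheta\wedge dx$.
Hence $\xi_1:=\ker\alpha_1$ is a contact structure near $\Si$, and $\xi_1=\xi$
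near $T$.

\setcounter{Claim}{0}
\begin{Claim}\label{claim:germ}
There is a contact embedding of a neighborhood of $\Si$, equipped with $\xi_1$,
into $(Y,\xi)$ that is the identity near $T$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:germ}]
The Liouville field of $\lambda$ is a section of $\xi_1\cap T\Si$ that points
outward along $T$. At its zeros we have $\xi_1=T\Si$ as oriented planes. The
relative Euler number of $\xi_1|_\Si$ is therefore $\chi(\Si)$, which equals
that of $\xi|_\Si$. In a trivialization of $TY$ the two plane fields are maps
$\Si\to S^2$ that agree near $T$. Their difference degree is half the difference
of the Euler numbers. Hence they are homotopic near $\Si$, relative to a
neighborhood of $T$.

Let $A\sub Y$ be the complement of a large open ball with compact closure that
contains $\Si$ and an overtwisted disk of $Y\wo T$. By homotopy extension and
Theorem \ref{thm:E}, applied to $A\cup\Si$, the germ $\xi_1$ extends to a
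contact structure on $Y$ that is overtwisted outside $A\cup\Si$ and homotopic to
$\xi$ relative to a neighborhood of $A\cup T$. We apply Theorem \ref{thm:E}
again, this time to $A\cup T$, and then Gray's theorem. This yields a
diffeomorphism that is the identity near $A\cup T$ and takes $\xi_1$ to $\xi$.
Claim \ref{claim:germ} follows.
\end{proof}

In the symplectization of $\alpha_1$, the symplectic form restricts to
$d(r\lambda)$ on $\Si\x(0,\infty)$. We define a surface in this hypersurface.
Outside the collar it is $\Si\x\{1\}$. Over the collar it is the product of $S^1$
with a regular curve $(x(s),r(s))$ such that $x'\le0$ and $r'\ge0$, which starts
along $\{r=1\}$ and ends by running to infinity along $\{x=0\}$. Since $re^{-x}$
has positive derivative along this curve, the surface is symplectic. Outside a
compact set it is a cylinder over $T$. We transport it by the lift of the
embedding of Claim \ref{claim:germ}, dilate it by a small factor, and truncate
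it at $r=r_0$. This proves Proposition \ref{prop:fill}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:ext} (Extension of deformations)}

We use coordinates $(v,w=q+ip)$ on $\C^2$, with the standard form $\om_0$. For
$a,b>0$ we write
\[
\Delta_a:=\{|v|\le a\},\qquad Q_{a,b}:=\{|q|\le a,\ 0\le p\le b\}.
\]
Let $\si$ be a symplectic form on a neighborhood $U$ of $\dd W$. A \emph{flow
box} for $\si$ is a symplectic embedding $\phi$ into $(U,\si)$ of a neighborhood
of $\Delta_a\x Q_{a,a}$ in $\{p\ge0\}$, which maps $\{p=0\}$ into $\dd W$. Its
\emph{interior} is the image of $\{|v|<a,\,|q|<a,\,0\le p<a\}$.

Theorem \ref{thm:ext} reduces to the following local statement.

\begin{prop}\label{prop:local}
Let $W$ and $(\om_k)$ be as in Theorem \ref{thm:ext}. Let $(\si_k)$ be a family
of symplectic forms on $U$ such that $\si_k=\om_k$ near $\dd W$, and $(\phi_k)$
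a family of flow boxes for $(\si_k)$. Let $(\gamma_k)$ be a family of one-forms,
supported in a compact set that lies in the interior of every $\phi_k$, such
that $\si_k+d\gamma_k$ is symplectic.

Then there is a compactly supported family of one-forms $\wt\gamma_k$ on $W$,
equal to $\gamma_k$ near $\dd W$ and equal to zero whenever $\gamma_k=0$, such
that the forms $\om_k+d\wt\gamma_k$ are symplectic and have a common funnel in
each component of $W$.
\end{prop}

The point is that the neighborhood on which $\si_k=\om_k$ may be much thinner
than the flow boxes. We prove the proposition after the theorem.

\begin{proof}[Proof of Theorem \ref{thm:ext}]
We put $\si_{k,s}:=\om_k+d\beta_{k,s}$ and choose a neighborhood $U$ of $\dd W$
with compact closure on which these forms are defined and symplectic. By Lemma
\ref{le:box} and compactness there are families of flow boxes
$\phi^1_{k,s},\dots,\phi^m_{k,s}$ for $\si_{k,s}$, and compactly supported
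functions $\chi_1,\dots,\chi_m$ with sum $1$ near $\dd W$, such that the support
of $\chi_l$ lies in the interior of $\phi^l_{k,s}$ for all $(k,s)$.

Let $n$ be a positive integer. For $j=1,\dots,n$ and $l=0,\dots,m$ we define
\[
\delta^j_{k,s}:=\beta_{k,js/n}-\beta_{k,(j-1)s/n},\qquad
\si^{j,l}_{k,s}:=\si_{k,(j-1)s/n}
+d\big((\chi_1+\dots+\chi_l)\,\delta^j_{k,s}\big).
\]
As $n\to\infty$, the forms $\delta^j_{k,s}$ tend to zero in $C^\infty$, uniformly
in $j,k,s$. We fix $n$ so large that all $\si^{j,l}_{k,s}$ are symplectic on
$U$. By the second part of Lemma \ref{le:box} we may also assume that each
family $\si^{j,l-1}$ has a family of flow boxes whose interiors contain the
support of $\chi_l$.

Near $\dd W$ we have $\si^{1,0}_{k,s}=\om_k$ and $\si^{j,m}=\si^{j+1,0}$. We may
therefore apply Proposition \ref{prop:local}, with parameter set $D\x[0,1]$, to
the pairs $(j,l)$ in lexicographic order. In step $(j,l)$ we take
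$\si:=\si^{j,l-1}$ and $\gamma:=\chi_l\delta^j$. This step produces a family of
symplectic forms on $W$ that equals $\si^{j,l}$ near $\dd W$ and has common
funnels, and we use it as the input of the next step.

Let $\wt\beta_{k,s}$ be the sum of the $nm$ resulting one-forms. Near $\dd W$ it
equals $\sum_j\delta^j_{k,s}=\beta_{k,s}$. It vanishes whenever all
$\delta^j_{k,s}$ vanish. This is the case if $s=0$, and if $\beta_{k,s'}=0$ for
all $s'$. Theorem \ref{thm:ext} follows.
\end{proof}

Let $(V,\om)$ be a symplectic four-manifold. By a \emph{slab} we mean a
\emph{closed} subset $P\sub V$, together with a symplectic identification of a
neighborhood of $P$ with an open subset of $\C^2$, under which
\[
P=\Delta_a\x Q,\qquad Q:=Q_{a,b}\cap\{p>0\}.
\]
The next result says that a slab can be made as thick as we wish.

\begin{prop}[Inflation]\label{prop:infl}
Let $(V,\om)$ be a connected symplectic four-manifold that contains a slab $P$
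and a funnel disjoint from $P$. Let $c>0$. Then there are a compactly supported
one-form $\mu$ on $V$, and a function $f\ge0$ with compact support in $\Int Q$
and integral $c$, such that
\[
d\mu=f(w)\,dq\wedge dp\ \text{ on }P,\qquad
\om+t\,d\mu\text{ is symplectic for all }t\in[0,1].
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We may assume that $W$ is connected. In the interior of the common funnel we
choose disjoint funnels $\F_0$ and $\F_1$ (Remark \ref{rem:funnel}). We will
leave the forms unchanged near $\F_0$. We choose $b\in(0,a)$ so small that for
every $k$ the set $\phi_k(\Delta_a\x Q_{a,b})$ misses $\F_0\cup\F_1$, and
$\si_k=\om_k$ near this set. Then $P_k:=\phi_k(\Delta_a\x Q)$ is a slab in
$(\Int W,\om_k)$. We put $c:=2a(a-b)$.

\setcounter{Claim}{0}
\begin{Claim}\label{claim:fam}
There are a function $f$ as in Proposition \ref{prop:infl} and a family of
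one-forms $\mu_k$, compactly supported in $\Int W\wo\F_0$, such that
$\om_k+t\,d\mu_k$ is symplectic for $t\in[0,1]$, and
$\phi_k^*d\mu_k=f\,dq\wedge dp$ on $\Delta_a\x Q_{a,b}$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:fam}]
We fix $k_0\in D$. By isotopy extension there is a family of diffeomorphisms
$\psi_k$ of $W$, equal to the identity near $\F_0\cup\F_1$, such that
$\psi_{k_0}=\id$ and $\psi_k\circ\phi_{k_0}=\phi_k$ near $\Delta_a\x Q_{a,b}$.
Then $\psi_k^*\om_k=\om_{k_0}$ near $X:=P_{k_0}\cup\F_0\cup\F_1$.

By Remark \ref{rem:funnel} there is an embedded arc $\ell\sub\Int W$ from
$P_{k_0}$ to $\F_1$ that meets $X$ only in its endpoints. Using Lemma
\ref{le:arc}, we modify $\psi_k$ away from $X$ so that $\psi_k^*\om_k=\om_{k_0}$
also holds near $\ell$. This equality then holds on a connected open
neighborhood $V\sub\Int W\wo\F_0$ of $P_{k_0}\cup\ell\cup\F_1$. We apply
Proposition \ref{prop:infl} to $(V,\om_{k_0})$, extend $\mu$ by zero, and put
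$\mu_k:=(\psi_k)_*\mu$. This proves Claim \ref{claim:fam}.
\end{proof}

By the choice of $c$, the rectangles $(Q_{a,a},dq\wedge dp)$ and
$\big(Q_{a,b},(1+f)\,dq\wedge dp\big)$ have the same area. By Moser's theorem
there is an area preserving diffeomorphism $g$ from the first to the second that
is the identity near $\{p=0\}$. Hence
\[
G_k:=\phi_k\circ(\id\x g)\circ\phi_k^{-1}:
\big(\phi_k(\Delta_a\x Q_{a,a}),\si_k\big)\to
\big(\phi_k(\Delta_a\x Q_{a,b}),\om_k+d\mu_k\big)
\]
is a symplectomorphism that is the identity near $\dd W$. The form
$\hat\gamma_k:=(G_k)_*\gamma_k$ extends by zero to $W$, and it equals $\gamma_k$
near $\dd W$. Consider
\begin{equation}\label{eq:t}
\om_k+t\,d\mu_k+d\hat\gamma_k.
\end{equation}
For $t=1$ this form is symplectic. Indeed, it equals $(G_k)_*(\si_k+d\gamma_k)$
on the image of $G_k$, and $\om_k+d\mu_k$ elsewhere.

If $k$ lies in the closed set $D_0:=\{k\,|\,\gamma_k=0\}$, then (\ref{eq:t}) is
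symplectic for all $t\in[0,1]$. Since the supports are compact, this remains
true for $k$ in an open neighborhood $D_1$ of $D_0$. We choose a smooth function
$t:D\to[0,1]$ that vanishes on $D_0$ and equals $1$ outside $D_1$. The family
$\wt\gamma_k:=t(k)\mu_k+\hat\gamma_k$ has the properties stated in Proposition
\ref{prop:local}.
\end{proof}

To prove Proposition \ref{prop:infl} we need a surface along which to inflate.
Let $\F\sub V$ be a funnel, identified with its model (\ref{eq:F}). Consider a
properly immersed oriented surface $C$ that is contained in the union of $\F$
and a compact set. We call $C$ \emph{balanced} iff
\[
\int_C\nu=0\quad\text{for every closed two-form $\nu$ on $V$ that vanishes on }\F.
\]
This property is preserved by compactly supported homotopies and by changes of
$C$ inside $\F$.

\begin{prop}[Symplectic surface]\label{prop:surf}
Let $(V,\om)$ be a connected symplectic four-manifold, $P$ a slab, $\F$ a funnel
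disjoint from $P$, and $w_0:=ib/2$. Then there is a connected, balanced, properly
embedded symplectic surface $C\sub V$ such that:
\begin{enumerate}[(i)]
\item $C\cap P=\Delta_a\x\{w_0\}$.
\item\label{surf:end} Outside a compact set, $C$ equals $T\x[R,\infty)$, where
$R>0$ and $T\sub\Int N$ is a transverse link that is null-homologous in $N$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:infl}]
We choose a funnel $\F$ in the interior of the given one, and a surface $C$ as
in Proposition \ref{prop:surf}. Since $C$ is connected and non-compact, its
normal bundle has a trivialization that extends the standard one over
$\Delta_a\x\{w_0\}$. Hence $C$ has a closed tubular neighborhood $C\x\D$, where
$\D\sub\C$ is a small disk around $0$, with the following properties. It meets
$P$ exactly in $\Delta_a\x(w_0+\D)$, with the given product structure. For large
$r$ it is the product of a tubular neighborhood $T\x\D\sub\Int N$ with the
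$r$-axis. After shrinking $\D$, all slices $C\x\{w\}$ are symplectic. Indeed,
this is an open condition on the compact part, and on the ends it means that
the links $T\x\{w\}$ are transverse.

Let $\tau$ be the pullback to $C\x\D$ of a non-negative two-form with compact
support in $\Int\D$ and integral $c$. We extend it by zero to $V$. Then $\tau$
is closed, $\tau\wedge\tau=0$, and $\om\wedge\tau\ge0$. Therefore
\begin{equation}\label{eq:tau}
\om+t\tau\text{ is symplectic for all }t\ge0.
\end{equation}
On $P$ we have $\tau=f\,dq\wedge dp$, with $f$ as required.

{\bf We cut off $\tau$.} For large $r$, the form $\tau$ is the pullback of a
compactly supported closed two-form on $\Int N$ that is Poincar\'e dual to
$c[T]=0$. It thus equals $d\lambda$ for a compactly supported one-form $\lambda$
on $\Int N$. We choose a smooth function $\chi$ that equals $1$ on $(0,1]$ and
$0$ on $[2,\infty)$. For large $L$ we define
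\[
\tau':=d\big(\chi(r/L)\lambda\big)\ \text{ on }N\x[L,\infty),\qquad
\tau':=\tau\ \text{ elsewhere}.
\]
This is a closed form with compact support. On $N\x[L,2L]$, in the coordinate
$u:=r/L\in[1,2]$, we have
\[
\om+t\tau'=L\,d\Big(u\alpha+\frac tL\chi(u)\lambda\Big).
\]
If $L$ is large, this is symplectic for all $t\in[0,1]$. By (\ref{eq:tau}) the
same then holds on all of $V$.

{\bf We show that $\tau'$ has a compactly supported primitive.} By Poincar\'e
duality it suffices to show that $\int_V\tau'\wedge\nu=0$ for every closed
two-form $\nu$. The closed set $\F$ has a contractible open neighborhood. After
subtracting an exact form, we may therefore assume that $\nu$ vanishes on $\F$.
Then $\tau'\wedge\nu=\tau\wedge\nu$, and the restriction of $\nu$ to $C\x\D$ has
compact support. By Stokes' theorem $\int_{C\x\{w\}}\nu$ is independent of $w$.
Since $C$ is balanced, we obtain
\[
\int_V\tau'\wedge\nu=c\int_C\nu=0.
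\]
Any compactly supported primitive $\mu$ of $\tau'$ satisfies the conclusion of
Proposition \ref{prop:infl}.
\end{proof}

It remains to construct the surface. The following lemma trades a double point
for a negative end. In it we use Darboux coordinates $(q_1,p_1,q_2,p_2)$ on
$\R^4$, and we write $E:=\{q_1>0\}$ and $e:=(1,0,0,0)$. A \emph{cone} is a set of
the form $\{sx\,|\,s>0,\,x\in\Lambda\}$, where $\Lambda\sub S^3$ is a link.

\begin{lem}\label{le:double}
Let $C\sub E$ be a properly immersed symplectic surface that misses a
neighborhood of $0$ in $\R^4$. Assume that its only singularities are finitely
many transverse double points, one of which is $e$. Then $C$ can be changed, in
an arbitrarily small neighborhood of the segment $[0,e]$, into a properly
immersed symplectic surface $C'\sub E$ with one double point less, which agrees
near $0$ with a cone contained in $E$. As an abstract surface, $C'$ is $C$ with
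two points removed.
\end{lem}

\begin{proof}
By a $C^1$-small change we make both branches of $C$ linear near $e$. Then
$C\wo\{e\}$ agrees near $e$ with the translate by $e$ of the cone over a link
$\Lambda$. We choose a contact isotopy of $S^3$ that moves $\Lambda$ into the
hemisphere $S^3\cap E$. For example, we may use a hyperbolic one-parameter
subgroup of $PU(2,1)$ whose repelling point is not on $\Lambda$ and whose
attracting point lies in the hemisphere.

The lift of this isotopy to $\R^4\wo\{0\}$ is generated by a Hamiltonian that is
homogeneous of degree two. We center this Hamiltonian at $e$ and cut it off
outside a small ball. The norm of its vector field is at most a constant times
the distance to $e$. Hence the flow exists on $\R^4\wo\{e\}$ and agrees with the
homogeneous flow near $e$. We apply its time-one map to $C\wo\{e\}$. The
resulting surface $C_1$ agrees near $e$ with the translate by $e$ of a cone
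contained in $E$.

Near $e$ the surface $C_1$ lies in $\{q_1>1\}$, and it stays away from $0$. By
general position we may therefore assume that it misses $[0,e]$. For small
$\delta>0$ the box
\[
Z:=\big\{-\delta\le q_1\le1+\delta,\ |p_1|,|q_2|,|p_2|\le\delta\big\}
\]
then satisfies
\begin{equation}\label{eq:Z}
C_1\cap Z\sub\{q_1>1\}.
\end{equation}
We choose a Hamiltonian $H=-h(p_1)\chi(q_1,q_2,p_2)$ with support in $\Int Z$,
such that $|h'|\le1$, $0\le\chi\le1$, and $H=-p_1$ near $[0,e]$. Its time-one map
$\psi$ is the translation by $-e$ near $e$. Along the flow we have
$\dot q_1=-h'\chi\ge-1$. Together with (\ref{eq:Z}) this gives
$\psi(C_1\cap Z)\sub E$. The surface $C':=\psi(C_1)$ has the required
properties. This proves Lemma \ref{le:double}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surf}]
By decreasing $\eps$ and shrinking $I$ we obtain sets $B'\sub\Int B$,
$N'\sub\Int N$, and a funnel $\F'\sub\Int\F$. We keep $\F'$ free until the last
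step. We define
\[
\Om:=V\wo(P\cup\F'),\qquad O:=\Int N\wo B'.
\]
The open set $\Om$ is connected by Remark \ref{rem:funnel}, and it contains
$O\x(0,\infty)$. Let $T_0\sub O$ be a small transverse unknot that bounds a disk
$S_0\sub O$.

\setcounter{Claim}{0}
\begin{Claim}\label{claim:imm}
There is a balanced, properly immersed symplectic plane $C_0\sub V$ that misses
$\F'$, meets $P$ in $\Delta_a\x\{w_0\}$, and equals $T_0\x[R,\infty)$ outside a
compact set. Its only singularities are finitely many transverse double points
in $\Om$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:imm}]
For small $\delta>0$ we put $\Delta:=\Delta_{a+\delta}$ and $w_1:=i(b+\delta)$.
The circle $\dd\Delta\x\{w_0\}$ bounds the disk
\[
S_1:=\big(\dd\Delta\x[w_0,w_1]\big)\cup\big(\Delta\x\{w_1\}\big)\sub\Om.
\]
In $V$ this disk is homotopic to $\Delta\x\{w_0\}$, relative to the boundary. We
form the connected sum of $-S_1$ and $S_0\x\{R\}$ along a path in $\Om$. This is
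a map from an annulus to $\Om$, with boundary circles $\dd\Delta\x\{w_0\}$ and
$T_0\x\{R\}$. Its symplectic area is
\[
R\int_{T_0}\alpha-\pi(a+\delta)^2,
\]
which is positive for large $R$. After a homotopy relative to the boundary, the
map is smooth, and it continues the symplectic surfaces $\Delta\x\{w_0\}$ and
$T_0\x[R,\infty)$ smoothly across their boundaries. Theorem \ref{thm:imm} turns
it into a symplectic immersion into $\Om$.

Let $C_0$ be the union of the three pieces. If $\nu$ is closed and vanishes on
$\F$, then
\[
\int_{C_0}\nu=\int_{\Delta\x\{w_0\}}\nu-\int_{S_1}\nu=0.
\]
Every self-intersection of $C_0$ lies on the annulus, which is a compact subset
of $\Om$. A generic $C^1$-small perturbation near the annulus proves Claim
\ref{claim:imm}.
\end{proof}

\begin{Claim}\label{claim:emb}
There is a connected, balanced, properly embedded symplectic surface $C_1\sub V$
that misses $\F'$, meets $P$ in $\Delta_a\x\{w_0\}$, and outside a compact set
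equals
\[
\big(T_-\x(0,r_0]\big)\cup\big(T_0\x[R,\infty)\big),
\]
where $r_0,R>0$ and $T_-\sub O$ is a transverse link, possibly empty.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:emb}]
Let $x_1,\dots,x_m$ be the double points of $C_0$. A closed hemisphere of $S^3$
admits a contact embedding into every Darboux ball. We choose $m$ disjoint such
embeddings into $O$. They lift to disjoint symplectic copies
$E_1,\dots,E_m\sub O\x(0,\infty)$ of the half-space $E$. In these copies, rays
from the origin are lines in the $r$-direction, and $|x|^2$ is comparable to $r$.

Since $\Om$ is connected, there is a compactly supported Hamiltonian
diffeomorphism of $\Om$ that moves each $x_j$ to the point $e\in E_j$. The image
of $C_0$ is the union of a compact set and a positive end. Since the funnel is
properly embedded, this image misses $B\x(0,r]$ for small $r$. Hence Lemma
\ref{le:double} applies in each $E_j$. It removes all double points, keeps the
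surface connected, and changes it only inside $\F\wo\F'$. The new ends are
symplectic cylinders over a link $T_-$, which is therefore transverse. This
proves Claim \ref{claim:emb}.
\end{proof}

If $T_-$ is empty, then we take $C:=C_1$. Otherwise we decrease $r_0$ so that
$r_0<\eps$ and
\begin{equation}\label{eq:low}
C_1\cap\big(B\x(0,r_0]\big)=T_-\x(0,r_0].
\end{equation}
We choose a connected Seifert surface $\Si_-$ for $T_-$ in the spherical shell
$\Int B\wo B'$. By Lemma \ref{le:unknot} there is a transverse knot
$T'\sub\Int N'$ that is null-homologous in $N'$, bounds an embedded disk in
$B'$, misses an overtwisted disk in $B'$, and satisfies
\[
\slk(T')\ge1-\chi(\Si_-)-\slk(T_-).
\]
Joining $\Si_-$ by a tube to the disk bounded by $T'$, we obtain a connected
Seifert surface $\Si$ for the split link $T_-\cup T'$. It has
$\chi(\Si)=\chi(\Si_-)-1$, so that $\slk(T_-\cup T')\ge-\chi(\Si)$. The
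complement of this link in $\Int B$ is overtwisted. Proposition \ref{prop:fill}
therefore provides a connected symplectic surface $S\sub\Int B\x(0,r_0]$ with
cylindrical boundary $(T_-\cup T')\x\{r_0\}$. We define
\[
C:=\big(C_1\wo(B\x(0,r_0))\big)\ \cup\ S\ \cup\ \big(T'\x[r_0,\infty)\big).
\]
By (\ref{eq:low}) the first two pieces meet only along $T_-\x\{r_0\}$. The last
two meet only along $T'\x\{r_0\}$. The third piece lies in $\F'$ and therefore
misses the first. Hence $C$ is a connected, properly embedded symplectic
surface. It is balanced, since it agrees with $C_1$ outside $\F$. It satisfies
(\ref{surf:end}) with $T:=T_0\cup T'$. This proves Proposition \ref{prop:surf}
and completes the proof of Theorem \ref{thm:ext}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:h} (Symplectic forms) and Corollary
\ref{cor:emb} (Symplectic embeddings)}

\begin{proof}[Proof of Theorem \ref{thm:h}]
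The manifold $M\wo\F$ is connected and non-compact. We choose a closed ball $Z_0$
in it that is disjoint from a compact set containing the supports of all
$\eta_k-\om$ and $\beta_k$. We also choose a connected compact domain
$Z\sub M\wo\F$ whose interior contains $Z_0$ and this compact set. Let $x$ be
the center of $Z_0$.

We apply Theorem \ref{thm:G} with $X:=M\wo\{x\}$ and $A:=M\wo\Int Z$. This gives
a homotopy $(\eta^t_k,\beta^t_k)$, $t\in[0,1]$, that starts at
$(\eta_k,\beta_k)$ and ends with $\eta^1_k=\om+d\beta^1_k$.

Let $U$ be a thin open neighborhood of $\dd Z_0$. On $U$ the pair
$(\eta_k^t,\beta_k^t)$ equals $(\om,0)$ if $t=0$ or $k\in\dd D$. It thus
satisfies (\ref{eq:hol}) over the whole boundary of $D\x[0,1]$. We apply Theorem
\ref{thm:G} again, with $X:=U$, $A:=\emptyset$, and parameter set $D\x[0,1]$. We
obtain one-forms $\lambda_{k,t}$ on $U$ such that $\om+d\lambda_{k,t}$ is
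symplectic, $\lambda_{k,1}=\beta^1_k$, and $\lambda_{k,t}=0$ if $t=0$ or
$k\in\dd D$.

On $W:=M\wo\Int Z_0$ the symplectic forms $\om+d\beta^1_k$ have the common
funnel $\F$. Theorem \ref{thm:ext} extends the deformation
$\lambda_{k,1-s}-\beta^1_k$ to a family $\wt\beta_{k,s}$ on $W$. The form
$\beta'_k:=\beta^1_k+\wt\beta_{k,1}$ vanishes near $\dd W$, and we extend it by
zero to $M$. Then $\om+d\beta_k'$ is symplectic, and $\beta'_k=\beta_k$ for
$k\in\dd D$.

On $W$, the path $\eta^t_k$ followed by the path
$\om+d(\beta^1_k+\wt\beta_{k,s})$ joins $\eta_k$ to $\om+d\beta_k'$. Near $\dd W$
it consists of $\eta^t_k$ followed by the reverse of $\om+d\lambda_{k,t}$. These
two families are homotopic relative to $\dd(D\x[0,1])$. By Remark \ref{rem:loop}
we can make the path constant near $\dd W$, and then extend it by $\om$ over
$Z_0$. This proves Theorem \ref{thm:h}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:emb}]
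The condition is clearly necessary. Assume that it holds. We identify $K$ with
$f(K)$ and extend $\si$ symplectically to an open set $X$ that is obtained from
$K$ by adding a collar. By Theorem \ref{thm:G} there is a path of symplectic
forms $\om+d\beta_s$ on $X$ from $\om$ to $\si$, with $\beta_0=0$. We apply
Theorem \ref{thm:ext} to $W:=M\wo\Int K$. This extends $\beta_s|_K$ to a
compactly supported family $\wt\beta_s$ on $M$ such that $\wt\beta_0=0$ and
$\om+d\wt\beta_s$ is symplectic. Moser's argument gives an isotopy $g_s$ with
$g_0=\id$ and $g_s^*\om=\om+d\wt\beta_s$. The map $g_1|_K$ is a symplectic
embedding of $(K,\si)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:class} (Classification)}

We call a compact domain $A\sub M$ \emph{full} iff no component of $M\wo A$ has
compact closure. Every compact set lies in the interior of a full domain. For
symplectic forms $\om,\si$ on $M$ we write $\om\sim_A\si$ iff the following two
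conditions hold. The difference $\si-\om$ has a primitive that vanishes near
$A$, and the two forms are joined by a path of non-degenerate forms that is
constant near $A$. In particular, they agree near $A$. The relation
$\sim_\emptyset$ means equality of formal classes.

\begin{lem}\label{le:step}
Let $A\sub K$ be full domains. Assume that $\om$ is overtwisted at infinity and
$\om\sim_A\si$. Then there is a compactly supported isotopy $h_s$, starting at
the identity and equal to the identity near $A$, such that $h_1^*\om\sim_K\si$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:G} there is a path of symplectic forms $\om+d\beta_s$ on $M$
from $\om$ to $\si$, such that $\beta_0=0$ and $\beta_s=0$ near $A$. Each
component of $M\wo K$ contains a funnel. Hence Theorem \ref{thm:ext} gives a path
of symplectic forms $\om+d\wt\beta_s$, where $\wt\beta_s$ is compactly supported,
vanishes for $s=0$, and equals $\beta_s$ near $K$. Moser's argument yields an
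isotopy $h_s$ of the stated kind with $h_s^*\om=\om+d\wt\beta_s$.

The primitive $\beta_1-\wt\beta_1$ of $\si-h_1^*\om$ vanishes near $K$. The
reverse of the path $\om+d\wt\beta_s$, followed by $\om+d\beta_s$, joins
$h_1^*\om$ to $\si$. Near $K$ it retraces itself, so by Remark \ref{rem:loop} it
can be made constant there. This proves Lemma \ref{le:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
We fix an exhaustion $Z_1\sub Z_2\sub\cdots$ of $M$ by full domains whose
interiors cover $M$.

We first prepare for (\ref{class:un}) and (\ref{class:max}). Consider pairs
$(g,K)$ of a diffeomorphism and a full domain such that $g^*\om\sim_K\si$. By
hypothesis $(\id,\emptyset)$ is such a pair. There are two ways of enlarging a
pair without changing $g$ near $K$.

{\bf Forward step.} We choose a full domain $L$ whose interior contains
$K\cup Z_i$. Since $g^*\om$ is overtwisted at infinity, Lemma \ref{le:step}
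gives $h$ with $h^*g^*\om\sim_L\si$. The new pair is $(g\circ h,L)$.

{\bf Backward step.} Assume that $\si$ is also overtwisted at infinity. We
choose a full domain $L$ whose interior contains $K\cup g^{-1}(Z_i)$. Lemma
\ref{le:step} gives $h$ with $h^*\si\sim_Lg^*\om$. The new pair is
$(g\circ h^{-1},h(L))$. The new map sends the new domain to $g(L)$, which
contains $Z_i$.

To prove {\bf statement (\ref{class:max})}, we perform the forward step for
$i=1,2,\dots$. On each compact set the resulting sequence of diffeomorphisms is
eventually constant. Its limit $g$ is an injective local diffeomorphism with
$g^*\om=\si$.

To prove {\bf statement (\ref{class:un})}, we perform both steps for each $i$.
Then the limit $g$ is also surjective. We run the isotopy of the $j$-th step
during the time interval $[1-2^{1-j},1-2^{-j}]$, reparametrized so that it is
constant near the endpoints. On each compact set the resulting path is constant
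for times close to $1$. It therefore extends to a smooth isotopy from $\id$ to
$g$.

We prove {\bf statement (\ref{class:ex})}. By Theorem \ref{thm:G} the given pair
is the formal class of some symplectic form $\om$. In each component of each set
$M\wo Z_i$ we choose a properly embedded ray. These rays form a locally finite
collection, and we may assume that they have disjoint closed tubular
neighborhoods $H_j\cong\R^3\x[0,\infty)$, lying in the same components.

Consider $\R^3\x[0,1]\sub H_j$ and the half-space $\{z\le1\}\sub\U$. Using a flow
box on each side, we glue these two symplectic manifolds along small open balls
in the faces $\R^3\x\{1\}$ and $\{z=1\}$. We discard the rest of these two faces.
As a smooth operation this attaches an open collar to the ball. Hence the result
is diffeomorphic to $H_j$, by a map that is the identity near $\dd H_j$. In this
way $H_j$ receives a symplectic form that equals $\om$ near $\dd H_j$ and has a
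funnel.

Doing this for all $j$, we obtain a form on $M$ that is overtwisted at infinity.
It agrees with $\om$ on the deformation retract $M\wo\bigcup_j\Int H_j$, and
therefore has the same formal class. This proves Theorem \ref{thm:class}.
\end{proof}

\begin{rem}\label{rem:rel}
If in (\ref{class:un}) we have $\om\sim_A\si$ for a full domain $A$, then we may
start with the pair $(\id,A)$. The resulting map $g$ is the identity near $A$.
\end{rem}

\subsection{Proof of Corollary \ref{cor:U} (Universal $\R^4$)}

\begin{proof}[Proof of Corollary \ref{cor:U}]
We identify $\U$ smoothly with $\R^4$ and denote its form by $\om$. The
positively oriented non-degenerate two-forms on a four-dimensional vector space
form a space that is homotopy equivalent to $S^2$. Hence there is one formal
class on $\R^4$ for each orientation. After applying a reflection if necessary,
{\bf statement (\ref{U:univ})} follows from Theorem \ref{thm:class}.

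We prove {\bf statement (\ref{U:hom})}. Let $f$ be the given embedding.
Translation in $z$ preserves $r\alpha$ and is therefore a Hamiltonian flow.
Cutting it off, we find a compactly supported Hamiltonian diffeomorphism $\psi$
such that $\psi(A)$ misses $A\cup f(A)$. By the disk theorem there is a
diffeomorphism $g$ of $\R^4$ that equals $f$ near $A$ and the identity near
$\psi(A)$.

The forms $g^*\om$ and $\om$ agree near the full domain $A':=A\cup\psi(A)$. The
pair $(\R^4,A')$ has cohomology only in degree one, and $S^2$ is simply
connected. Hence $g^*\om\sim_{A'}\om$. By Remark \ref{rem:rel} we can correct $g$
to a symplectomorphism $\Phi$ of $\U$ without changing it near $A'$. The map
\[
(\Phi\circ\psi^{-1}\circ\Phi^{-1})\circ\psi
\]
is a compactly supported Hamiltonian diffeomorphism, and it equals $f$ near $A$.

We prove {\bf statement (\ref{U:symp})}. Let $\mathcal S$ and $\mathcal N$ be the
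spaces of symplectic and of non-degenerate forms that equal $\om$ outside a
compact set. The space $\mathcal N$ is weakly equivalent to the fourfold loop
space of $S^2$, so $\pi_i\mathcal N=\pi_{i+4}(S^2)$ is finite. By the Poincar\'e
lemma with compact supports, every sphere in $\mathcal S$ has the form
$\om+d\beta_k$ with $\beta_k$ compactly supported. Every compact subset of $\U$
misses some funnel. Hence Theorem \ref{thm:h} shows that
$\pi_i\mathcal S\to\pi_i\mathcal N$ is injective, and $\pi_i\mathcal S$ is finite
for $i\ge1$. The statement now follows from the exact sequence of Moser's
fibration $\Symp_c(\U)\to\Diff_c(\R^4)\to\mathcal S$.
\end{proof}

\appendix
\section{Auxiliary results}\label{sec:aux}

\subsection{Symplectic and contact geometry}

The first lemma enters the proof of Theorem \ref{thm:ext}.

\begin{lem}\label{le:box}
Let $(\si_k)$ be a family of symplectic forms near $\dd W$, and $x\in\dd W$.
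There is a family of flow boxes $\phi_k$ for $\si_k$ with $\phi_k(0)=x$. It can be
chosen so that every form that is $C^\infty$-close to $\si_k$ has a flow box
close to $\phi_k$, depending smoothly on the form and on $k$.
\end{lem}

\begin{proof}
Let $p\ge0$ be a defining function for $\dd W$, and $X_p$ its Hamiltonian vector
field with respect to $\si_k$. Since $D$ is contractible, there is a family of
hypersurface germs $S_k$ through $x$ that are transverse to $X_p$. We define $q$
by $q|_{S_k}=0$ and $dq(X_p)=1$. The Hamiltonian flows of $q$ and $p$ commute, and
$\{q=p=0\}$ is a symplectic surface. We obtain an area preserving coordinate $v$
on it by integrating the area form in a chart, and we extend $v$ invariantly
under the two flows. The inverse of $(v,q,p)$ is a flow box, and by compactness
we can choose its size $a$ independently of $k$. For a nearby form we repeat the
construction with the same $p$ and $S_k$. The second statement then follows from
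the smooth dependence of solutions of ordinary differential equations on their
data.
\end{proof}

The next lemma enters the proof of Proposition \ref{prop:local}.

\begin{lem}\label{le:arc}
Let $(\om_k)$ be a family of symplectic forms that agree near a closed set $X$.
Let $k_0\in D$, and let $\ell$ be an embedded arc that meets $X$ exactly in its
two endpoints. Then there is a compactly supported family of diffeomorphisms
$\psi_k$, equal to the identity near $X$, such that $\psi_k^*\om_k=\om_{k_0}$
near $X\cup\ell$.
\end{lem}

\begin{proof}
We put $\om^t:=\om_{k_0+t(k-k_0)}$. The closed two-form $\dot\om^t$ pulls back to
zero on $\ell$ for dimension reasons. The fiberwise homotopy operator of a thin
tubular neighborhood of $\ell$ therefore gives a primitive $\lambda^t$ of
$\dot\om^t$. It vanishes at the points of $\ell$, and it vanishes identically
over the parts of $\ell$ near the endpoints. We cut it off in the normal
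direction. Then it has compact support in the complement of $X$, and
$d\lambda^t=\dot\om^t$ near $X\cup\ell$. The vector field $Y^t$ defined by
$\om^t(Y^t,\cdot)=-\lambda^t$ vanishes on $\ell$ and near $X$. We define $\psi_k$
to be its time-one map.
\end{proof}

The following lemma enters the proof of Proposition \ref{prop:surf}.

\begin{lem}\label{le:unknot}
Let $B$ and $N$ be as in the definition of a funnel, and $m\ge1$. There is a
transverse knot $T\sub\Int N$ with $\slk(T)\ge2m-1$ that is null-homologous in
$N$, bounds an embedded disk in $B$, and misses an overtwisted disk in $B$.
\end{lem}

\begin{proof}
The circles $\{\rho=\pi,\,z=z_j\}$, with $z_1<\dots<z_{2m}$ in $\Int I$, are
Legendrian unknots with Thurston--Bennequin invariant $\operatorname{tb}=0$. We
orient them alternately. We form the Legendrian connected sum of consecutive
circles along Legendrian approximations of vertical segments in $N$. The result
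is null-homologous in $N$. It is a connected sum of unknots that are separated by
horizontal disks, and hence an unknot in $B$. Since
$\operatorname{tb}(\Lambda\#\Lambda')
=\operatorname{tb}(\Lambda)+\operatorname{tb}(\Lambda')+1$, it has
$\operatorname{tb}=2m-1$. Its two transverse push-offs have self-linking numbers
$\operatorname{tb}\pm\operatorname{rot}$, and we take $T$ to be one for which this
number is largest. The construction takes place near $\{z_1\le z\le z_{2m}\}$, so
$T$ misses a horizontal overtwisted disk above this set.
\end{proof}

\subsection{Topology}

\begin{rem}\label{rem:funnel}
The interior of a funnel is contractible. Decreasing $\eps$ and replacing $I$ by
an interval in $\Int I$ gives a funnel in this interior, and disjoint intervals
give disjoint funnels. Funnels and slabs are closed topological submanifolds of
codimension zero whose boundaries are connected and bicollared. Hence the
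complement of finitely many disjoint funnels and slabs in a connected manifold is
connected.
\end{rem}

\begin{rem}\label{rem:loop}
Consider a path of non-degenerate two-forms whose restriction to a neighborhood
of a closed set is a contractible loop. Then the path is homotopic, with fixed
endpoints, to one that is constant near this set. To see this, we substitute a
cut-off function for the parameter of the contraction. The same argument applies
to families of paths, relative to $\dd D$.
\end{rem}

\end{document}
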